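\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ph}{\mathsf P}
\newcommand{\Ss}{\mathsf S}
\newcommand{\Ts}{\mathsf T}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\vv}{\mathfrak v}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\allowdisplaybreaks

\title[Unconditional Convergence of the MBO Scheme]{Unconditional Convergence of the Multiphase, Volume-Preserving MBO Scheme on Weighted Manifolds}
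\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the multiphase thresholding scheme of Merriman, Bence, and Osher on a closed weighted manifold, with and without volume constraints. The known convergence theorems for more than two phases assume that no interfacial energy is lost in the limit. We remove this assumption. In every dimension $d\ge2$ and for every initial partition of finite perimeter, the volume-preserving scheme subconverges to a De Giorgi varifold solution of weighted, volume-preserving mean curvature flow. Without the constraint, the limit is an integral Brakke flow which transports the phases. An example shows that varifolds cannot be avoided: for the constrained scheme, both the energy convergence and the conclusion of the conditional theorem can fail. The main new tool is a positivity property of the stress tensor of the thresholding energy, valid for all partitions.

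\medskip
\noindent\textbf{Mathematical Subject Classification (MSC2020)}: 53E10, 49Q20 (Primary), 49Q15, 58J35, 65M12 (Secondary)
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The MBO scheme \cite{MBO} moves a partition by alternating heat flow with pointwise thresholding. It is a standard method for simulating grain growth. With a constraint on the size of each phase it is also used to cluster data \cite{JME}, and its large-data limit is then a volume-preserving scheme on a weighted manifold \cite{KL}. The present paper concerns the limit of this scheme as the step size $h$ tends to zero.

For two phases and no constraint, the comparison principle gives convergence to the viscosity solution \cite{BG,Ev}. In all other cases the theory rests on the observation of Esedo\=glu and Otto \cite{EO} that thresholding dissipates an approximation $E_h$ of the perimeter. Laux and Otto used it to obtain distributional, Brakke, and De Giorgi solutions \cite{LO1,LO2,LO3}. General surface tensions and mobilities are treated in \cite{LL1}, and a volume constraint for two phases in \cite{LS}. The result closest to ours is that of Kr\"amer \cite{K}, who showed that the multiphase, volume-preserving scheme on a weighted manifold converges to a De Giorgi solution. All of these theorems assume that the time integral of $E_h$ converges to that of the perimeter of the limit. This has been verified for smooth and for mean convex two-phase flows \cite{SY,FL}; see also the discussion in \cite{KL2}.

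We prove convergence without that assumption. Theorem~\ref{thm:main} gives the conclusion of \cite{K} with oriented varifolds in place of the perimeter measures, and it contains the theorem of \cite{K} as a special case. Theorem~\ref{thm:brakke} shows that the unconstrained multiphase scheme converges to an integral Brakke flow whose velocity moves the phases. As a consequence, the energies of that scheme do converge for a short time if the initial interface has density below two, which allows triple junctions. Finally, Theorem~\ref{thm:example} shows that the theorem of \cite{K} becomes false if its assumption is simply deleted.

Unconditional results are known for other approximations. The scalar Allen--Cahn equation converges to a Brakke flow \cite{Il} and to a De Giorgi varifold solution \cite{HL}; our solution concept is modelled on the latter and on \cite{K}. A volume-preserving version is treated in \cite{Ta}. Recently, Laux and Takasao \cite{LT} obtained rectifiable Brakke flows from a particular Allen--Cahn system, and De Gennaro and Stuvard \cite{DS} obtained integral Brakke flows from the two-phase Almgren--Taylor--Wang scheme in dimension at most seven.

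For phase fields, such proofs begin with an upper bound on the discrepancy between the two parts of the energy. We replace it by Lemma~\ref{lem:stress}: the stress tensor of $E_h$ is positive semidefinite up to localization errors. This follows from a random version of the triangle inequality behind the estimate $E_{N^2h}\le E_h$ of \cite{EO}. Serre's determinant inequality \cite{Se} then forces the stress to degenerate in one direction, at a rate which is a power of $h$. That rate is enough for a monotonicity formula. Related estimates for tensors with bounded divergence appear in recent work on the anisotropic Michael--Simon inequality \cite{DP,DGPR}. Integrality is proved by Allard's projection method \cite{Al2,DDG}; compare \cite{DRP} for phase fields. For the sharp dissipation we compare each iterate with a transported copy of its predecessor, a device which is also used in \cite{DS}. The velocity is identified as in \cite{MR,ST}.

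One case remains incomplete. With volume constraints and at least three phases, we prove that the limit varifolds are averages of integral varifolds, but not that they are themselves integral. We also claim no localized Brakke inequality in the presence of a constraint.

Chapter~\ref{sec:main} states the results and derives the convergence theorems from a list of intermediate statements. Chapter~\ref{sec:notation} collects notation and known results, Chapter~\ref{sec:kernel} contains the heat kernel estimates, and Chapter~\ref{sec:proofs} gives the remaining proofs.

\section{Main Results and Structure of Proof}\label{sec:main}
Let $M$ be a closed, connected, smooth Riemannian manifold of dimension $d\ge2$, and let $\mu=\rho\Vol$ with $\rho$ smooth and positive. Put $\dv_\mu\xi=\rho^{-1}\dv(\rho\xi)$ and $\LL=\dv_\mu\nabla$, and let $\Ph_t$ be the heat semigroup of $\LL$. A \emph{partition} is a measurable map $\chi$ from $M$ to the standard basis of $\R^P$, and $\Omega_i=\{\chi_i=1\}$. Starting from a partition $\chi^0$ of finite perimeter, the scheme selects partitions $\chi^n$ with
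\begin{equation}\label{scheme}
\chi^n\cdot U^n=\max_iU^n_i,\qquad U^n:=\Ph_h\chi^{n-1}-m^n .
\end{equation}
In the \emph{constrained} scheme, all phases have positive volume, and $m^n\in\R^P$ satisfies $\sum_im_i^n=0$ and $\int\chi^n\,d\mu=\int\chi^0\,d\mu$. In the \emph{free} scheme, $m^n=0$. Ties may be broken in any admissible way. We set $\chi_h(t)=\chi^n$ for $t\in[nh,(n+1)h)$, and interpolate all other quantities indexed by $n$ in the same way.

To a partition we associate
\begin{equation}\label{densities}
u=\Ph_{h/2}\chi,\qquad e=\frac{1-|u|^2}{\sqrt h},\qquad \Ss=2\sqrt h\sum_i\nabla u_i\otimes\nabla u_i,\qquad \Ts=e\,\mathrm{Id}-\Ss .
\end{equation}
The thresholding energy and its limit are
\[
E_h(\chi)=\frac1{\sqrt h}\sum_i\int\chi_i\,\Ph_h(1-\chi_i)\,d\mu=\int e\,d\mu,\qquad E(\chi)=c_0\sum_i\int\rho\,|\nabla\chi_i|,\qquad c_0=\frac1{\sqrt\pi}.
\]
Let $\vv_i[\chi]$ be the image of the measure $2\sqrt h|\nabla u_i|^2\mu$ under $x\mapsto(x,-\nabla u_i/|\nabla u_i|)$. It is a measure on the unit sphere bundle $SM$, whose points we write as $(x,\nu)$.

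\begin{definition}[De Giorgi Varifold Solution]\label{def:sol}
Let $\chi\in C([0,\infty);L^1(M))$ be a family of partitions with $\chi(0)=\chi^0$, and let $\vv_i=\vv_{i,t}\,dt$ be Radon measures on $SM\times(0,\infty)$. They form a De Giorgi varifold solution if there are $H_i,V_i\in L^2_{loc}(\vv_i)$ and $\Lambda\in L^2_{loc}([0,\infty);\R^P)$ with the following properties. Here $\xi$ and $\zeta$ are smooth vector fields and functions on $M\times[0,\infty)$ with compact support, and
\[
W_i:=\Lambda_i-H_i-\la\nu,\nabla\log\rho\ra .
\]
\begin{enumerate}[a)]
\item Compatibility: $\int\chi_i\dv\xi\,d\Vol dt=\int\la\nu,\xi\ra\,d\vv_i$.
\item Curvature: $\sum_i\int(\dv\xi-\la\nu,\nabla_\nu\xi\ra)\,d\vv_i=\sum_i\int H_i\la\nu,\xi\ra\,d\vv_i$.
\item Velocity: $\int\zeta(\cdot,0)\chi_i^0\,d\Vol+\int\partial_t\zeta\,\chi_i\,d\Vol dt+\int\zeta V_i\,d\vv_i=0$.
\item Motion law: $\sum_i\int(V_i-W_i)\la\nu,\xi\ra\,d\vv_i=0$.
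\item De Giorgi's inequality: put $\mathcal E(t)=c_0\sum_i\int\rho\,d\vv_{i,t}$ and $\mathcal E(0)=E(\chi^0)$. For a.e.\ $s<t$, and for $s=0$ and a.e.\ $t$,
\[
\mathcal E(t)+\frac{c_0}2\sum_i\int_{SM\times(s,t)}(V_i^2+W_i^2)\,\rho\,d\vv_i\le\mathcal E(s).
\]
\end{enumerate}
In the constrained case $\int\chi(t)\,d\mu$ is required to be constant, and in the free case $\Lambda=0$.
\end{definition}

\begin{rem}\label{rem:K}
Suppose $\vv_{i,t}=|\nabla\chi_i(t)|\otimes\delta_{\mathbf n_i}$, where $\mathbf n_i$ is the outer normal. Up to the orientation of the normal, b), c) and e) then give the three conditions of \cite[Definition 1]{K}. In that definition $\Lambda_i$ is the weighted mean of $H_i+\la\mathbf n_i,\nabla\log\rho\ra$, and this choice can only decrease $\int W_i^2\rho\,d\vv_i$.
\end{rem}

\begin{theorem}[Main Theorem]\label{thm:main}
Consider the constrained or the free scheme. Every sequence $h\downarrow0$ has a subsequence along which $\chi_h(t)\to\chi(t)$ in $L^1$ for all $t$, and $\vv_i[\chi_h(t)]\,dt\rightharpoonup c_0\rho\,\vv_i$. The limit is a De Giorgi varifold solution. For a.e.\ $t$, the unoriented varifold of $\frac12\sum_i\vv_{i,t}$ is an average of integral varifolds.

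If, in addition,
\begin{equation}\label{EC}
\limsup_{h\downarrow0}\int_0^TE_h(\chi_h(t))\,dt\le\int_0^TE(\chi(t))\,dt,
\end{equation}
then $\vv_{i,t}=|\nabla\chi_i(t)|\otimes\delta_{\mathbf n_i}$ for a.e.\ $t<T$.
\end{theorem}

By Remark~\ref{rem:K}, the last statement recovers \cite[Theorem 1]{K}. More can be said in two cases.

\begin{theorem}[Integral Flows]\label{thm:brakke}
Suppose that the scheme is free, or that $P=2$. Along a further subsequence, the measures $e\mu$ of $\chi_h(t)$ converge to a measure $\omega_t$ for every $t\ge0$. For a.e.\ $t$ we have $\omega_t=2c_0\rho\,\theta\,\HH^{d-1}\llcorner\Sigma_t$, where $(\Sigma_t,\theta)$ is an integral varifold with generalized mean curvature $\vec H$ in $M$. Up to null sets, $\Sigma_t$ contains $\bigcup_i\partial^*\Omega_i(t)$, and $\theta\ge2$ on the rest of $\Sigma_t$. The normal field
\begin{equation}\label{law}
\vec v=\vec H-(\nabla\log\rho)^\perp+\frac1{2\theta}\sum_i\Lambda_i\mathbf n_i\mathbf 1_{\partial^*\Omega_i}
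\end{equation}
lies in $L^2(\omega_t\,dt)$, and $\partial_t\chi_i=\la\vec v,\mathbf n_i\ra|\nabla\chi_i|\,dt$.

For the free scheme, $\omega_0=c_0\rho\sum_i|\nabla\chi_i^0|$, and Brakke's inequality holds: for all $0\le s<t$ and all smooth $\zeta\ge0$,
\begin{equation}\label{brakke}
\int\zeta(\cdot,t)\,d\omega_t-\int\zeta(\cdot,s)\,d\omega_s\le\int_s^t\!\!\int\big(\partial_\tau\zeta+\la\nabla\zeta,\vec v\ra-\zeta|\vec v|^2\big)\,d\omega_\tau\,d\tau .
\end{equation}
\end{theorem}

We fix an isometric embedding $M\subset\R^N$ and put $\mathcal K_s(z)=(4\pi s)^{-(d-1)/2}\exp(-|z|^2/4s)$.

\begin{corollary}\label{cor}
Let $\Sigma^0=\bigcup_i\partial^*\Omega_i^0$ satisfy $\limsup_{s\downarrow0}\sup_{x\in M}\int_{\Sigma^0}\mathcal K_s(y-x)\,d\HH^{d-1}(y)<2$. Then there is $T>0$ such that \eqref{EC} holds for every limit of the free scheme.
\end{corollary}

For instance, the limit superior equals $3/2$ for a $C^1$ network in a surface whose singularities are $120^\circ$ triple junctions. For the constrained scheme, \eqref{EC} can fail at later times.

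\begin{theorem}[Loss of Interface]\label{thm:example}
For every $d\ge2$ there are a smooth weight on the flat torus $\mathbb T^d$, a partition $\chi^0$ into four phases with flat interfaces, and a time $t_0>0$ with the following properties. The constrained scheme converges as $h\downarrow0$, but \eqref{EC} fails for all $T>t_0$. For large $T$, the limit is not a De Giorgi solution on $(0,T)$ in the sense of \cite[Definition 1]{K}.
\end{theorem}

We now state the intermediate results. Write $u^n,e^n,\Ss^n$ for the quantities \eqref{densities} of $\chi^n$, and put
\[
\delta^n=\chi^n-\chi^{n-1},\qquad w^n=u^n-u^{n-1},\qquad J^n=-\frac2{\sqrt h}\sum_iw_i^n\nabla u_i^n,\qquad\Lambda^n=-\frac{2m^n}{c_0\sqrt h}.
\]
By \eqref{scheme}, $\delta^n\cdot U^n\ge0$ pointwise. The two dissipation terms are
\[
D_n(\zeta)=h^{-3/2}\int\zeta|w^n|^2\,d\mu,\qquad G_n(\zeta)=2h^{-3/2}\int\zeta\,\delta^n\cdot U^n\,d\mu,
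\]
and we abbreviate $D_n=D_n(1)$, $G_n=G_n(1)$. Expanding $|u^n|^2-|u^{n-1}|^2$ and using $m^n\cdot\int\delta^n\,d\mu=0$ gives
\begin{equation}\label{EI}
E_h(\chi^{n-1})-E_h(\chi^n)=h(D_n+G_n).
\end{equation}
In particular, $E_h(\chi^n)$ and $\sum_nh(D_n+G_n)$ are bounded uniformly in $h$.

The approximate first variation is $\mathcal F_h(\chi,\xi)=\int(e\dv_\mu\xi-\Ss:\nabla\xi)\,d\mu$. We write $|\xi|_2=|\xi|+|\nabla\xi|+|\nabla^2\xi|$, and $\Gamma(\chi)$ for the support of $\nabla\chi$. A partition is called \emph{$K$-critical} if the following two conditions hold.
\begin{enumerate}[({A}1)]
\item $E_h(\chi)\le K$, and $\Gamma(\chi)$ is covered by $Kh^{-(d-1)/2}$ balls of radius $\sqrt h$.
\item There is a measure $\phi$ with $\phi(M)\le K$ and $|\int\Ts:\nabla\xi\,d\mu|\le\int(|\xi|+\sqrt h|\xi|_2)\,d\phi$ for all smooth $\xi$.
\end{enumerate}

\begin{lemma}[Euler--Lagrange Equation]\label{lem:EL}
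For small $h$ and all $n\ge1$ we have $|\Lambda^n|\le C(1+\sqrt{D_n})$ and
\begin{equation}\label{EL}
\Big|\mathcal F_h(\chi^n,\xi)+\int\la J^n,\xi\ra\,d\mu-c_0\Lambda^n\cdot\int\chi^n\dv_\mu\xi\,d\mu\Big|\le\sqrt h\int|\xi|_2\,d\phi^n,
\end{equation}
where the measure $\phi^n$ does not depend on $\xi$ and has mass at most $C(1+\sqrt{D_n})$. If $|m^n|\le1/8$, then $\chi^n$ satisfies (A1) with $K=C$ and is $C(1+\sqrt{D_n})$-critical.
\end{lemma}

The term $D_n$ controls the velocity. The next lemma shows that $G_n$ controls the slope, so no variational interpolation is needed.

\begin{lemma}[Slope Term]\label{lem:slope}
For smooth $\xi$ and $\zeta\ge0$,
\[
G_n(\zeta)\ge-\mathcal F_h(\chi^{n-1},\zeta\xi)+c_0\Lambda^n\cdot\int\chi^{n-1}\dv_\mu(\zeta\xi)\,d\mu-\frac12\int\zeta\,\Ss^{n-1}(\xi,\xi)\,d\mu-C(\zeta,\xi)\sqrt h .
\]
\end{lemma}

\begin{lemma}[Local Energy Balance]\label{lem:local}
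Suppose that the scheme is free, or that $P=2$. For smooth functions $\zeta_n$,
\[
\int\zeta_n(e^n-e^{n-1})\,d\mu=h\Big(\int\la J^n,\nabla\zeta_n\ra\,d\mu-D_n(\zeta_n)-G_n(\zeta_n)\Big)+r_n,
\]
where $\sum_{nh\le T}|r_n|\le C_T\sup_n\|\zeta_n\|_\infty+o(1)\sup_n\|\zeta_n\|_{C^3}$. For the free scheme, $C_T=0$.
\end{lemma}

The core of the paper is a static compactness theorem, which plays the role of \cite{HT} for thresholding. Let $\Phi$ be the standard normal distribution function and $I=\Phi'\circ\Phi^{-1}$.

\begin{proposition}[Compactness of Critical Partitions]\label{prop}
Let $h\downarrow0$, and let $\chi_h$ be $K$-critical partitions for a fixed $K$.
\begin{enumerate}[a)]
\item We have $(e-\tr\Ss)\mu\rightharpoonup0$ and $h^{-1/2}\int(\sqrt h|\nabla u_i|-I(u_i))^2\,d\mu\to0$.
\item If $e\mu\rightharpoonup\omega$, then $\omega=2c_0\rho\,\theta\,\HH^{d-1}\llcorner\Sigma$ with $\Sigma$ rectifiable and $\theta\in\mathbb N$. As unoriented varifolds, $\sum_i\vv_i[\chi_h]\rightharpoonup\omega\otimes\delta_{T_x\Sigma}$.
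\item If also $\chi_h\to\chi$ in $L^1$, then $\theta\ge2$ a.e.\ on $\Sigma\setminus\bigcup_i\partial^*\Omega_i$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Compactness.} Let $\Psi(s)=2\int_0^sI$, so that $\Psi(1)=c_0$. The function $I$ is $\frac34$-H\"older and satisfies $I(s)^{3/2}\le Cs(1-s)$. Hence
\begin{equation}\label{chain}
\Psi(u_i^n)-\Psi(u_i^{n-1})=2I(u_i^n)w_i^n+O(|w^n|^{7/4}).
\end{equation}
We have $\|I(u_i^n)\|_2\le Ch^{1/4}$, $\|w^n\|_2=h^{3/4}\sqrt{D_n}$, and $\|w^n\|_1\le C\sqrt h$ by Lemma~\ref{lem:basic}. So the two terms on the right have $L^1$ norms at most $Ch\sqrt{D_n}$ and $Ch^{5/4}D_n^{3/4}$. Lemma~\ref{lem:basic} also gives $\|\Psi(u_i)-c_0\chi_i\|_1\le C\sqrt h$ and $\|\nabla u\|_1\le C$. Thus $\|\chi_h(t)-\chi_h(s)\|_1\le C|t-s|^{1/2}+o(1)$ on bounded intervals, and a subsequence converges in $L^1$ for all $t$.

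Passing to further subsequences, $\Lambda_h\rightharpoonup\Lambda$ in $L^2_{loc}$, the monotone functions $E_h(\chi_h(t))$ converge for all $t$, and $\vv_i^h:=\vv_i[\chi_h(t)]\,dt\rightharpoonup c_0\rho\,\vv_i$. The discrete velocities $V_i^h=w_i/(h|\nabla u_i|)$ satisfy $\frac12\sum_i\int\zeta(V_i^h)^2\,d\vv_i^h\le\int D_n(\zeta)\,dt$ for $\zeta\ge0$. So we may assume $V_i^h\vv_i^h\rightharpoonup c_0\rho V_i\vv_i$, with
\begin{equation}\label{Dlow}
\liminf_{h\downarrow0}\int D_n(\zeta)\,dt\ge\frac{c_0}2\sum_i\int\zeta V_i^2\rho\,d\vv_i .
\end{equation}

\emph{Step 2: Properties a) and c).} The times with $D_n>K$ have measure at most $C/K$. At all other times $t\ge h$, Lemma~\ref{lem:EL} allows us to apply Proposition~\ref{prop}. The quantities in part a) of the proposition are uniformly bounded, so both limits hold after integration in time. In particular $E_h(\chi_h(t))\to\mathcal E(t)$ for a.e.\ $t$. By Cauchy--Schwarz and \eqref{chain}, up to errors vanishing in $L^1_{loc}$,
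\[
2\sqrt h|\nabla u_i|\nabla u_i=\nabla\Psi(u_i),\qquad2\sqrt h|\nabla u_i|^2V_i^h=\frac{\Psi(u_i^n)-\Psi(u_i^{n-1})}h .
\]
Since $\Psi(u_i)\to c_0\chi_i$, these identities give a) and c).

\emph{Step 3: Properties b), d), e).} We have $\int\la J,\xi\ra\,d\mu\,dt=\sum_i\int V_i^h\la\nu,\xi\ra\,d\vv_i^h$. So Step 2 and \eqref{EL} yield
\begin{equation}\label{ELlim}
\sum_i\int\big(\dv_\mu\xi-\la\nu,\nabla_\nu\xi\ra-\Lambda_i\la\nu,\xi\ra\big)\rho\,d\vv_i=-\sum_i\int V_i\la\nu,\xi\ra\rho\,d\vv_i .
\end{equation}
Together with Lemma~\ref{lem:slope}, this gives
\begin{equation}\label{Glow}
\liminf_{h\downarrow0}\int G_n(\zeta)\,dt\ge c_0\sum_i\int\zeta\Big(V_i\la\nu,\xi\ra-\frac12\la\nu,\xi\ra^2\Big)\rho\,d\vv_i .
\end{equation}
Let $(W_i)_i$ be the orthogonal projection of $(V_i)_i$ in $\bigoplus_iL^2(\rho\vv_i)$ onto the closure of the tuples $(\la\nu,\xi\ra)_i$. Put $H_i=\Lambda_i-W_i-\la\nu,\nabla\log\rho\ra$. Then d) holds, and \eqref{ELlim} is b) for the field $\rho\xi$. For $\zeta=1$ and fields $\xi$ supported in $(s,t)$, the supremum of the right-hand side of \eqref{Glow} is $\frac{c_0}2\sum_i\int_{SM\times(s,t)}W_i^2\rho\,d\vv_i$. Now e) follows from \eqref{EI}, \eqref{Dlow} and $E_h(\chi^0)\to E(\chi^0)$.

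\emph{Step 4: The remaining claims.} The unoriented varifolds $(2c_0\rho)^{-1}\sum_i\vv_i[\chi_h(t)]$ lie in a compact metrizable set, so a subsequence generates a Young measure in $t$. Its barycenter is $\frac12\sum_i\vv_{i,t}$. By Proposition~\ref{prop}\,b), the part generated by the times with $D_n\le K$ is carried by a closed set of integral varifolds. The rest has mass at most $C/K$, and we let $K\to\infty$.

Finally, by a) the projection of $\vv_{i,t}$ to $M$ dominates $|\nabla\chi_i(t)|$, with equality only if $\nu=\mathbf n_i$ a.e. Assumption \eqref{EC} forces equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brakke}]
By Lemma~\ref{lem:local}, the functions $t\mapsto\int\zeta e\,d\mu$ have locally bounded variation, uniformly in $h$. Helly's theorem gives $\omega_t$ for all $t$. By Fatou's lemma, for a.e.\ $t$ the number $D_n$ with $n=\lfloor t/h\rfloor$ is bounded along a subsequence. Proposition~\ref{prop} then shows that $\omega_t$ has the stated form, and that every such subsequence has the same varifold limit. Discarding the times with $D_n>K$ as before, we find that $\frac12\sum_i\vv_{i,t}$, unoriented, is the varifold $(\Sigma_t,\theta)$.

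Let $\omega=\omega_t\,dt$ and define $\vec v$ by $J\mu\,dt\rightharpoonup\vec v\,\omega$. Then $\vec v(x,t)$ is an average of the vectors $V_i\nu$, so it is normal and square integrable. Equation \eqref{ELlim} and property a) give \eqref{law}. By Jensen's inequality in \eqref{Dlow}, and by taking the supremum over $\xi$ in \eqref{Glow}, each of the two lower limits is at least $\frac12\int\zeta|\vec v|^2\,d\omega$. For the free scheme, summing Lemma~\ref{lem:local} therefore gives \eqref{brakke}. From \eqref{brakke}, property a) and lower semicontinuity of the perimeter as $t\downarrow0$, we get $\omega_0\ge c_0\rho\sum_i|\nabla\chi_i^0|$. Equality holds because the total masses agree.

It remains to identify the velocity. By Lemma~\ref{lem:local}, the space-time divergence of $(\vec v,1)\omega$ is a Radon measure. By a) and c), $\chi_i$ is locally of bounded variation in space-time, and its space-time gradient is absolutely continuous with respect to $\omega$. Let $\mathcal S$ be its reduced boundary. At $\HH^d$-a.e.\ point of $\mathcal S$, the blow-ups of $(\vec v,1)\omega$, normalized by $r^{-d}$, converge to a positive multiple of $(\vec v,1)\HH^d$ on the tangent plane of $\mathcal S$. At a.e.\ such point the divergence has finite upper $d$-density, so the limit is divergence-free. Hence $(\vec v,1)$ is tangent to $\mathcal S$, which is the claim.
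\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We use Huisken's monotonicity argument \cite{Hu}. The mean curvature of $(\Sigma_t,\theta)$ in $\R^N$ is $\vec v-f$ for a bounded normal field $f$. Test \eqref{brakke} with $\mathcal K/\rho$, where $\mathcal K(y,t)=\mathcal K_{t_1-t}(y-x)$, and use the identity $\partial_t\mathcal K+\dv_\Sigma\nabla\mathcal K+|\nabla^\perp\mathcal K|^2/\mathcal K=0$ in $\R^N$. With $Y=\vec v-\nabla^\perp\mathcal K/\mathcal K$, the integrand becomes $\mathcal K(\la Y,f\ra-|Y|^2)\le C\mathcal K$. Gronwall's inequality and $t_1\downarrow t$ give
\[
\theta(x,t)\le\exp(Ct)\int_{\Sigma^0}\mathcal K_t(y-x)\,d\HH^{d-1}(y)<2
\]
a.e.\ for small $t$. By Theorem~\ref{thm:brakke}, $\theta=1$ and $\Sigma_t=\bigcup_i\partial^*\Omega_i(t)$. Thus $\omega_t(M)=E(\chi(t))$.
\end{proof}

\section{Notation and Prerequisites}\label{sec:notation}
A dot denotes the product in $\R^P$, and $\|\cdot\|_q$ is the norm of $L^q(\mu)$. Constants may depend on $M$, $\rho$, $P$, the bound on the energy and the prescribed volumes. We put $\ell=h^{1/4}$, so that $\sqrt h/\ell=\ell$. For a nonconstant partition we use the majorant
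\[
b(x)=h^{-1/2}\exp\big(-\dist(x,\Gamma(\chi))/\sqrt h\big).
\]
Under (A1) we have $\int b\,d\mu\le C$. A partition of $\R^d$ is \emph{flat} if it is constant or consists of two half-spaces. A \emph{blow-up} of $\chi$ at $x$ is the partition $z\mapsto\chi(\exp_x(\sqrt hz))$. A flat interface has the profile $u_i=\Phi(\la z,\nu\ra)$ in these coordinates, and energy $2\int\Phi(1-\Phi)=2c_0$ per unit area.

We use the following known results; for the first three see \cite{BGL,Ro} and \cite[Chapter 4]{K}.
\begin{enumerate}[i)]
\item For $t\le1$ and $k\le3$, the heat kernel $p$ satisfies
\[
|\nabla_x^kp(t,x,y)|\le Ct^{-\frac{d+k}2}\exp\Big(-\frac{c\dist^2(x,y)}t\Big),\qquad p(t,x,y)\ge ct^{-\frac d2}\exp\Big(-\frac{C\dist^2(x,y)}t\Big).
\]
\item Take normal coordinates on a ball of fixed small radius, let $|x|\le C\ell$, and let $t\in\{h/2,h\}$. Then the Lebesgue density of $p(t,x,\cdot)\mu$ differs from the Euclidean heat kernel by at most $C\sqrt h\,h^{-d/2}\exp(-c|x-y|^2/h)$. The same bound holds for $\sqrt h\nabla_x$ of the difference. This follows from the parametrix expansion and i), since the metric is Euclidean up to $O(\ell^2)$ at distance $O(\ell)$.
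\item For $t\le1$ we have $t|\nabla\Ph_tf|^2\le C(\Ph_tf^2-(\Ph_tf)^2)$. In particular $|\Ss|\le Ce$.
\item For a partition of finite perimeter, $E_h(\chi)\to E(\chi)$ \cite[Theorem 3]{LL2}.
\item Serre's inequality \cite{Se}: a smooth, compactly supported field $\mathsf A$ of positive semidefinite symmetric matrices on $\R^d$ satisfies $\int(\det\mathsf A)^{1/(d-1)}\le C_d\|\dv\mathsf A\|_{L^1}^{d/(d-1)}$.
\item Allard's theorem \cite[5.5]{Al1}: a $(d-1)$-varifold in $\R^N$ with bounded first variation, whose weight has positive upper $(d-1)$-density almost everywhere, is rectifiable.
\end{enumerate}
We also need a version of Allard's strong constancy lemma \cite{Al2,DDG}, and include its proof.

\begin{lemma}\label{lem:const}
Let $f_j$ be bounded in $L^1(\R^k)$ and converge to $f\in L^1$ in distributions. Suppose that $|\int f_j\dv\eta|\le C\|\eta\|_\infty+\eps_j\|D\eta\|_\infty$ for all test fields $\eta$, where $\eps_j\to0$. Then $f_j\to f$ locally in measure.
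\end{lemma}
\begin{proof}
By Hahn--Banach, $\nabla f_j=g_j+\dv R_j$ with measures satisfying $\|g_j\|\le C$ and $\|R_j\|\le C\eps_j$. After a slight mollification they are smooth. Write
\[
f_j=(1-\Delta)^{-1}(f_j-\dv g_j)-(1-\Delta)^{-1}\dv\dv R_j .
\]
The last term tends to zero in distributions, and also in measure by the Calder\'on--Zygmund weak $(1,1)$ estimate. The first term is precompact in $L^1_{loc}$, so it converges to $f$.
\end{proof}

\section{Estimates Involving Heat Kernels}\label{sec:kernel}
Throughout this chapter $v_s=\Ph_s\chi$.

\begin{lemma}\label{lem:basic}
Let $E_h(\chi)$ be bounded. For $0<s\le h$ and $1\le k\le3$,
\[
\|\chi-v_s\|_1\le C\sqrt h,\qquad\|\nabla^kv_s\|_1\le C\sqrt h\,s^{-k/2},\qquad\|\nabla^kv_s\|_\infty\le Cs^{-k/2},
\]
and $|\chi-v_s|+\sqrt s|\nabla v_s|\le C\exp(-c\dist^2(\cdot,\Gamma(\chi))/s)$. In particular $e+|\Ss|\le Cb$. The iterates satisfy $\|w^n\|_1\le\|\delta^n\|_1\le C\sqrt h$.
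\end{lemma}
\begin{proof}
Subtract the constant $\chi(x)$ under the convolution. By i), both $|\chi-v_s|(x)$ and $s^{k/2}|\nabla^kv_s|(x)$ are at most $C\int_{\{\chi(y)\ne\chi(x)\}}p(Cs,x,y)\,d\mu(y)$. This gives the pointwise bounds. The integral over $x$ is $C\int\chi\cdot(1-\Ph_{Cs})\chi\,d\mu$, which is at most $C\sqrt hE_h(\chi)$ by the spectral theorem. For the last claim, use
\[
|\delta^n|\le C\big(|w^n|^2+|\chi^n-u^n|+|\chi^{n-1}-u^{n-1}|\big)
\]
and $hD_n\le C$.
\end{proof}

To move heat kernels across a differential operator $\mathcal P$ we use
\begin{equation}\label{comm}
\frac d{ds}\int\Ph_sf\cdot\mathcal P\,\Ph_{t-s}k\,d\mu=\int\Ph_sf\cdot[\LL,\mathcal P]\,\Ph_{t-s}k\,d\mu .
\end{equation}
The order of the commutator exceeds that of $\mathcal P$ by at most one. For the first variation we need a local version. Put $\mathcal B(f,k)=\int f\cdot\dv_\mu(\xi k)\,d\mu$.

\begin{lemma}\label{lem:FV}
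Let $E_h(\chi)$ be bounded and $w\in L^2(M;\R^P)$. There are measures $\phi,\phi'$, independent of $\xi$, with $\phi(M)\le C$ and $\phi'(M)\le Ch^{-3/4}\|w\|_2$, such that
\begin{align*}
\Big|\frac2{\sqrt h}\mathcal B(\chi,\Ph_h\chi)+\mathcal F_h(\chi,\xi)\Big|&\le\sqrt h\int|\xi|_2\,d\phi,\\
\frac2{\sqrt h}\Big|\mathcal B(\chi,\Ph_{h/2}w)+\int w\cdot\nabla_\xi u\,d\mu\Big|&\le\sqrt h\int|\xi|_2\,d\phi' .
\end{align*}
\end{lemma}
\begin{proof}
Let $\Xi$ be the symmetric part of $\nabla\xi$, with a sum over the components understood. Integration by parts gives
\begin{equation}\label{rellich}
\mathcal B(\LL f,k)-\mathcal B(f,\LL k)=-\int\Big(2\,\Xi(\nabla f,\nabla k)+k\cdot\la\nabla\dv_\mu\xi,\nabla f\ra\Big)\,d\mu .
\end{equation}
For $f=v_s$ and $k=v_{h-s}$, the left-hand side is the derivative of $\mathcal B(v_s,v_{h-s})$. Integrate over $s\in(0,h/2)$ and note that $-\frac2{\sqrt h}\mathcal B(u,u)=\int e\dv_\mu\xi\,d\mu$. The last term of \eqref{rellich} contributes an admissible error, because $h^{-1}\int_0^{h/2}|\nabla v_s|\,ds$ is bounded in $L^1$. Thus, with $\mathsf c(s)=\int\Xi(\nabla v_s,\nabla v_{h-s})\,d\mu$ and up to that error,
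\[
-\frac2{\sqrt h}\mathcal B(\chi,\Ph_h\chi)=\int e\dv_\mu\xi\,d\mu-\frac4{\sqrt h}\int_0^{h/2}\mathsf c(s)\,ds .
\]
Replacing $\mathsf c(s)$ by $\mathsf c(h/2)$ turns the right-hand side into $\mathcal F_h(\chi,\xi)$, at the cost $4h^{-1/2}\int_0^{h/2}s|\mathsf c'(s)|\,ds$. By the Bochner formula, $\nabla\LL f$ equals the weighted connection Laplacian of $\nabla f$ up to $O(|\nabla f|)$. One integration by parts therefore gives
\[
|\mathsf c'(s)|\le C\int|\xi|_2\big(|\nabla^2f||\nabla k|+|\nabla f||\nabla^2k|+|\nabla f||\nabla k|\big)\,d\mu .
\]
The bracket has $L^1$ norm at most $C/s$ by Lemma~\ref{lem:basic}. This proves the first estimate.

For the second, use \eqref{rellich} with $f=v_s$ and $k=\Ph_{h/2-s}w$, and take $\phi'=Ch^{-1}\int_0^{h/2}|\nabla f|(|k|+|\nabla k|)\,ds\;\mu$. Its mass is bounded as claimed, since $\|\nabla f\|_2\le Ch^{1/4}s^{-1/2}$ and $\|k\|_{H^1}\le C(h/2-s)^{-1/2}\|w\|_2$.
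\end{proof}

The next lemma is the key to Proposition~\ref{prop}. Fix $y\in M$ and a unit vector $\nu\in T_yM$. Choose normal coordinates $z=(\bar z,z_d)$ at $y$ in which $\nu$ is the last basis vector, and extend $\nu$ by normalizing $\partial_d$. Put $\Ss_\nu^\perp=\tr\Ss-\Ss(\nu,\nu)\ge0$. Transfer $\chi$ to $\R^d$, extending it by a constant outside a ball of fixed radius. Let $F_x(z,z')$ equal $1$ if $\chi(x+\sqrt{2h}z)\ne\chi(x+\sqrt{2h}z')$, and $0$ otherwise.

Let $A,B$ be random vectors of the following kind. The components $\bar A,\bar B$ are independent with law $N(0,\frac12\mathrm{Id})$. Independently of them, $(A_d,B_d)$ has the density $|s+t|\,\Phi'(s+t)$ on $\{st>0\}$. Define
\[
Q_{y,\nu}(x)=h^{-1/2}\,\EE\big[F_x(0,A)+F_x(A,A+B)-F_x(0,A+B)\big].
\]
By the triangle inequality, $0\le Q_{y,\nu}\le Cb$ near $y$.

\begin{lemma}[Positivity of the Stress]\label{lem:stress}
For every nonconstant partition and every smooth $\psi\ge0$ supported in $B_{C\ell}(y)$,
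\begin{equation}\label{stress}
\int\psi\,\Ts(\nu,\nu)\,d\mu\ge\int\psi\Big(\frac12\Ss_\nu^\perp+Q_{y,\nu}\Big)d\mu-C\int(\ell\psi+\sqrt h|\nabla\psi|)\,b\,d\mu .
\end{equation}
\end{lemma}
\begin{proof}
By ii), replacing $e$ and $\Ss$ by their Euclidean versions changes them by $O(\sqrt h\,b)$. Also $d\mu=\rho(y)(1+O(\ell))\,dx$. So we may work in $\R^d$. We write $f\simeq f'$ if $|\int\psi(f-f')|\le C\sqrt h\int|\nabla\psi|\,b$. For random vectors $X,X'$ with Gaussian tails, the substitution $x\mapsto x-\sqrt{2h}X$ shows that
\begin{equation}\label{shift}
h^{-1/2}\EE F_x(X,X')\simeq h^{-1/2}\EE F_x(0,X'-X).
\end{equation}
Indeed, $F_x(z,z')$ vanishes unless $\dist(x,\Gamma)\le C\sqrt h(|z|+|z'|)$. The same holds with a polynomial weight inside the expectation.

Let $Y,Y'$ be independent with law $N(0,\frac12\mathrm{Id})$. Then $\sqrt h\,e=\EE F_x(Y,Y')$, and Gaussian integration by parts gives $\sqrt h\,\Ss_{dd}=-4\EE[Y_dY'_dF_x(Y,Y')]$. The vectors $Z=Y'-Y$ and $Y'+Y$ are independent standard Gaussians, and $-4Y_dY_d'=Z_d^2-(Y'_d+Y_d)^2$. So \eqref{shift} yields
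\[
e+\Ss_{dd}\simeq h^{-1/2}\EE[Z_d^2F_x(0,Z)] .
\]
A direct integration shows that $A_d$ and $B_d$ are standard Gaussians, and that $A_d+B_d$ has the density $s^2\Phi'(s)$. Hence the right-hand side above equals $h^{-1/2}\EE F_x(0,A+B)$. Both $A$ and $B$ are centered Gaussians with covariance $\mathrm{diag}(\frac12\mathrm{Id},1)$.

Let $\tilde u(x)=\EE\chi(x+\sqrt{2h}\tilde Y)$, where $\tilde Y$ is Gaussian with half that covariance, and put $\tilde e=(1-|\tilde u|^2)/\sqrt h$. By \eqref{shift} again,
\[
Q_{y,\nu}\simeq2\tilde e-(e+\Ss_{dd}),\qquad\text{that is,}\qquad e-\Ss_{dd}\simeq2(e-\tilde e)+Q_{y,\nu}.
\]
Finally, $u(x)=\EE\tilde u(x+\sqrt{2h}(\bar X,0))$ with $\bar X\sim N(0,\frac14\mathrm{Id})$. Bessel's inequality for the functions $1,2\bar X_1,\dots,2\bar X_{d-1}$ gives
\[
e(x)-\EE\tilde e\big(x+\sqrt{2h}(\bar X,0)\big)\ge\tfrac14\Ss_\nu^\perp(x),
\]
and the left-hand side is $\simeq e-\tilde e$.
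\end{proof}

\section{Proofs}\label{sec:proofs}
\begin{proof}[Proof of Lemma~\ref{lem:EL}]
The function $\max_iU_i^n$ is Lipschitz, and its gradient equals $\nabla U^n_i$ a.e.\ on $\{\chi_i^n=1\}$. Hence $\mathcal B(\chi^n,U^n)=\int\dv_\mu(\xi\max_iU^n_i)\,d\mu=0$. Since $U^n=\Ph_h\chi^n-\Ph_{h/2}w^n-m^n$, Lemma~\ref{lem:FV} gives \eqref{EL}. Note also that $\|J^n\|_1\le C\sqrt{D_n}$.

A bound on the multiplier is proved in \cite{KL}; here is a short argument for the form we need. Suppose $|\Lambda^n|/(1+\sqrt{D_n})\to\infty$ along some $h\downarrow0$ and $n=n_h$. By Lemma~\ref{lem:basic}, we may assume that $\chi^n$ converges in $L^1$ to a partition $\bar\chi$ with the prescribed volumes, and that $\Lambda^n/|\Lambda^n|\to\bar\Lambda$. Dividing \eqref{EL} by $|\Lambda^n|$ shows that $\bar\Lambda\cdot\bar\chi$ is constant. All phases of $\bar\chi$ are present, so all $\bar\Lambda_i$ agree. This contradicts $\sum_i\bar\Lambda_i=0$ and $|\bar\Lambda|=1$.

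Property (A2) follows from \eqref{EL} and
\[
\Big|\int\chi^n\dv_\mu\xi\,d\mu\Big|\le\int|\xi||\nabla u^n|\,d\mu+C\int|\xi|_2|\chi^n-u^n|\,d\mu .
\]
For (A1), let $|m^n|\le1/8$ and $v=\Ph_h\chi^{n-1}$. At a point $x\in\Gamma(\chi^n)$ we have $\max_iv_i\le3/4$, since otherwise one phase would win strictly near $x$. Hence $1-|v|^2\ge1/8$ on $B_{c\sqrt h}(x)$. As $\int(1-|v|^2)\,d\mu\le C\sqrt h$, a $\sqrt h$-separated subset of $\Gamma(\chi^n)$ has at most $Ch^{-(d-1)/2}$ points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slope}]
Let $\chi=\chi^{n-1}$, let $\chi_s$ be its image under the flow of $\xi$ at time $s$, and put $\Theta(s)=\int\zeta\chi_s\cdot U^n\,d\mu$. By \eqref{scheme}, $G_n(\zeta)\ge2h^{-3/2}(\Theta(h)-\Theta(0))$. With $\mathcal Df=\dv_\mu(\xi f)$ we have $\Theta^{(k)}(s)=\int\chi_s\cdot\mathcal D^k(\zeta U^n)\,d\mu$. Lemma~\ref{lem:EL} gives $|m^n|\le C$, so $|\Theta'''|\le C/h$ by Lemma~\ref{lem:basic}. Therefore
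\[
G_n(\zeta)\ge2h^{-1/2}\Theta'(0)+\sqrt h\,\Theta''(0)-C\sqrt h .
\]
By Lemma~\ref{lem:FV} for the field $\zeta\xi$, the term $2h^{-1/2}\Theta'(0)$ gives the first two terms of the claim. Next apply \eqref{comm} to $\mathcal P=\mathcal D^2(\zeta\,\cdot)$. The commutator has order three, so Lemma~\ref{lem:basic} gives
\[
\Theta''(0)=\int u\cdot\mathcal D^2(\zeta u)\,d\mu+O(1)=-\int\zeta|\nabla_\xi u|^2\,d\mu+O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We drop the index $n$ from $\delta$, $w$ and $\zeta$.

\emph{Step 1:} The numbers $\eps_n=h^{-1}\int_0^{h/2}(h/2-s)^{-1/2}\|\Ph_s\delta\|_1\,ds$ are bounded, and $\sum_{nh\le T}h\eps_n\to0$.

Boundedness follows from $\|\delta\|_1\le C\sqrt h$. By Lemma~\ref{lem:EL}, $\sum_{nh\le T}|m^n|^2\le C_T$. So all but boundedly many steps satisfy $n\ge2$ and $|m^n|,|m^{n-1}|\le1/8$. In such a step, $\delta$ is supported within distance $C\sqrt h$ of $\Gamma(\chi^{n-1})$, and $\chi^{n-1}$ satisfies (A1). For large $R$ this gives
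\[
\|\Ph_s\delta\|_1\le CR^{d/2}h^{1/4}\|\Ph_s\delta\|_2+C\exp(-cR^2)\sqrt h .
\]
By log-convexity, $\|\Ph_s\delta\|_2\le\|\delta\|_2^{1-2s/h}\|w\|_2^{2s/h}\le Ch^{1/4}(hD_n)^{s/h}$. Since $\sum_{nh\le T}h(hD_n)^\tau\le C_Th^\tau$ for $0<\tau\le\frac12$, the claim follows on letting $h\downarrow0$ and then $R\to\infty$.

\emph{Step 2: The balance.} We have
\[
\int\zeta(e^n-e^{n-1})\,d\mu=-hD_n(\zeta)-\frac2{\sqrt h}\int\zeta w\cdot u^{n-1}\,d\mu .
\]
Let $v_s=\Ph_s\chi^{n-1}$. Apply \eqref{comm} first to multiplication by $\zeta$ and then to $\mathcal P=\nabla_{\nabla\zeta}$, using $\|\nabla^2v_{h-s}\|_\infty\le C/h$. This gives
\begin{align*}
\int\zeta w\cdot u^{n-1}\,d\mu-\int\zeta\delta\cdot v_h\,d\mu&=\int_0^{h/2}\!\!\int\Ph_s\delta\cdot\big(2\nabla_{\nabla\zeta}v_{h-s}+(\LL\zeta)v_{h-s}\big)\,d\mu\,ds\\
&=h\int w\cdot\nabla_{\nabla\zeta}u^{n-1}\,d\mu+O(h^{3/2}\eps_n\|\zeta\|_{C^3}).
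\end{align*}
Replacing $u^{n-1}$ by $u^n$ in the last integral changes it by $\frac12\int|w|^2\LL\zeta\,d\mu$. Since $v_h=U^n+m^n$, we obtain the claimed identity with
\[
r_n=c_0\Lambda^n\cdot\int\zeta\delta\,d\mu+O\big((h\eps_n+h^2D_n)\|\zeta\|_{C^3}\big).
\]
This settles the free case.

\emph{Step 3: The volume flux for $P=2$.} With $v=v_h$ we have
\[
\delta_1=\delta_1(v_1-v_2)^2+2\delta_1(1-|v|^2).
\]
Where $\delta\ne0$, we have $|v_1-v_2|\le\delta\cdot U^n+2|m^n|$. So the first term has $L^1$ norm at most $C(h^{3/2}G_n+h|\Lambda^n|)$.

For the second term, let $Z$ be a standard Gaussian in $T_yM$. Let $f(y)$ be the probability that $\chi^{n-1}$ takes different values at the two points $\exp_y(\pm\sqrt hZ)$. Then $0\le f\le1$, and $\|f\|_1\le C\sqrt h$ as in Lemma~\ref{lem:basic}. Moreover,
\[
1-|v|^2=\Ph_{h/2}f+O(\sqrt h).
\]
Indeed, in $\R^d$, if $y$ has the law $p(h/2,x,\cdot)$, then the points $y\pm\sqrt hZ$ are independent with law $p(h,x,\cdot)$, and the identity is exact. On $M$, by ii) and Taylor expansion of $\exp$, the laws of the pairs agree with the Euclidean ones up to $O(\sqrt h)$ in total variation.

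By \eqref{comm}, $\int\zeta\delta_1\Ph_{h/2}f\,d\mu=\int\zeta w_1f\,d\mu+O(h\eps_n\|\zeta\|_{C^2})$, and $\|w\|_2\|f\|_2\le Ch\sqrt{D_n}$. Using $|\Lambda^n|\le C(1+\sqrt{D_n})\le Ch^{-1/2}$, we conclude
\[
\Big|\Lambda^n\cdot\int\zeta\delta\,d\mu\Big|\le Ch(1+D_n+G_n)\|\zeta\|_\infty+Ch|\Lambda^n|\eps_n\|\zeta\|_{C^2}.
\]
The sum of the last terms vanishes by Cauchy--Schwarz and Step 1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
We may assume that $\chi_h$ is nonconstant and that $\phi_h\ge b\mu$. Put $\omega_h=e\mu$.

Fix a finite atlas, a subordinate partition of unity $(\eta_k)$, and a standard mollifier $\varphi$. For $\alpha=(k,x)$ with $x\in\R^d$, let $\psi_\alpha=\eta_k\,\varphi_\ell(x-\cdot)$ in the $k$-th chart, and let $y_\alpha$ be the point with coordinates $x$. We write $d\alpha$ for summation over $k$ and integration over $x$. Then $\int\psi_\alpha\,d\alpha=1$ and $\int|\nabla\psi_\alpha|\,d\alpha\le C/\ell$.

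Sum \eqref{stress} over an orthonormal basis, apply it to $\psi\psi_\alpha$, and integrate in $\alpha$. This gives $\int\psi(d\,e-\tr\Ss)\,d\mu\ge\frac{d-1}2\int\psi\tr\Ss\,d\mu$ up to the error in \eqref{stress}. After enlarging $\phi_h$ by a constant factor, we obtain
\begin{equation}\label{trace}
\int\psi(\tr\Ss-\kappa e)\,d\mu\le\int(h^\beta\psi+\sqrt h|\nabla\psi|)\,d\phi_h\qquad\text{for all smooth }\psi\ge0,
\end{equation}
with $\kappa=\frac{2d}{d+1}<2$ and $\beta=\frac14$. We will improve this to $\kappa=1$.

\emph{Step 1: Monotonicity.} Suppose \eqref{trace} holds for some $\kappa\in[1,2)$ and $\beta>0$. Let $1\le A\le h^{-\beta}/\log(1/h)$. Put $\la s\ra=\sqrt{1+s^2}$, $\gamma(s)=\exp(-\la s\ra)$, and
\[
\Theta_x(r)=\int\gamma(|y-x|/r)\,d\omega_h(y),
\]
with distances taken in $\R^N$. We claim that there is a set $\mathcal G_A$ with $\omega_h(M\setminus\mathcal G_A)\le CA^{-1/2}$ such that
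\begin{equation}\label{dens}
\Theta_x(r)\ge cA^{-d}r^{d-1}(\sqrt h/r)^{\kappa-1}\qquad\text{for }x\in\mathcal G_A,\ A\sqrt h\le r\le1/A .
\end{equation}

Let $\mathcal G_A$ consist of the points $x$ with $\Theta_x(\sqrt h)\ge h^{(d-1)/2}/A$ and $\phi_h\le A\,\omega_h$ on all balls centered at $x$. By the Besicovitch covering theorem, the second condition fails on a set of $\omega_h$-measure at most $C/A$. For the first, cover $M$ by balls $B$ of radius $\sqrt h$ with bounded overlap. If the condition fails somewhere in $B$, then $\omega_h(B)\le Ch^{(d-1)/2}/A$. In any case $\omega_h(B)\le Ch^{(d-1)/2}\exp(-\dist(B,\Gamma)/\sqrt h)$. Taking the geometric mean and summing with (A1) gives the bound $CA^{-1/2}$.

Fix $x\in\mathcal G_A$ and write $s=|y-x|/r$. Test (A2) with $\xi=\gamma(s)X$, where $X=\frac12\nabla|y-x|^2$. We have $|X|\le rs$, $\nabla X=\mathrm{Id}+O(rs)$, and $|\xi|+\sqrt h|\xi|_2\le C(r+\sqrt h/r)\la s\ra\gamma$. Since $\Ts(X,X)\le e|X|^2$ and $\gamma'\le0$,
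\[
\Ts:\nabla\xi\ge\gamma\tr\Ts+s\gamma'e-Crs\gamma\,b .
\]
Now $\tr\Ts=d\,e-\tr\Ss$ and $r\Theta_x'=-\int s\gamma'\,d\omega_h$. So \eqref{trace} gives
\[
r\Theta_x'\ge(d-\kappa)\Theta_x-C\big(r+\sqrt h/r+h^\beta\big)\int\la s\ra\gamma\,d\phi_h .
\]
The function $\la s\ra\gamma$ is decreasing and at most $\gamma-s\gamma'$. Hence the last integral is at most $A(\Theta_x+r\Theta_x')$, and
\[
\frac{r\Theta_x'}{\Theta_x}\ge d-\kappa-CA\big(r+\sqrt h/r+h^\beta\big).
\]
The error has bounded integral against $dr/r$ over $[A\sqrt h,1/A]$. Since $\Theta_x(A\sqrt h)\ge h^{(d-1)/2}/A$, we get \eqref{dens}.

\emph{Step 2: The stress degenerates.} We claim that there are $\beta\in(0,\frac14]$ and unit vectors $\nu_\alpha\in T_{y_\alpha}M$, measurable in $\alpha$, such that
\begin{equation}\label{degenerate}
\iint\psi_\alpha\Ts(\nu_\alpha,\nu_\alpha)\,d\mu\,d\alpha\le Ch^\beta .
\end{equation}

Apply Step 1 with $\kappa=\frac{2d}{d+1}$, $A=h^{-1/(4d(d+1))}$ and $r=\ell$. It gives $\Theta_x(\ell)\ge cA^{-d}\ell^{d+\kappa-2}$ on the $C\ell$-neighborhood of $\mathcal G_A$. On the other hand, $\int\Theta_x(\ell)\,d\Vol(x)\le C\ell^d$. So the set $\mathcal N$ of those $\alpha$ for which the support of $\psi_\alpha$ meets $\mathcal G_A$ has measure
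\[
|\mathcal N|\le CA^d\ell^{2-\kappa}=Ch^{1/(4(d+1))}.
\]

Fix a chart $k$. Let $\mathsf A_0(x)=\int\psi_{(k,x)}\Ts^{ij}\,d\mu$ be the mollified coordinate matrix of $\Ts$. Testing (A2) with mollified fields shows that $\|\dv\mathsf A_0\|_{L^1}\le C(1+\sqrt h/\ell^2)\le C$. Let
\[
\sigma(x)=\int_{\operatorname{supp}\eta_k}\ell^{-d}\tilde\varphi\big((x-y)/\ell\big)\,b(y)\,d\mu(y),
\]
where $\tilde\varphi\ge0$ is a test function equal to $1$ on the support of $\varphi$. Then $\|\sigma\|_{L^1}+\ell\|\nabla\sigma\|_{L^1}\le C$. Freezing the coefficients at $x$ costs $O(\ell\sigma)$, so Lemma~\ref{lem:stress} shows that $\mathsf A=\mathsf A_0+C\ell\sigma\,\mathrm{Id}$ is positive semidefinite. Its divergence is bounded in $L^1$.

By Serre's inequality, the least eigenvalue $\lambda$ of $\mathsf A$ is bounded in $L^{d/(d-1)}$. We use H\"older's inequality on $\mathcal N$, and $|\Ts|\le Ce$ on its complement:
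\[
\int\lambda\,dx\le C|\mathcal N|^{1/d}+C\omega_h(M\setminus\mathcal G_A)+C\ell\le Ch^\beta .
\]
Choosing $\nu_\alpha$ dual to a corresponding eigencovector gives \eqref{degenerate}.

\emph{Step 3: Proof of a).} Put $q=\int\psi_\alpha(\Ss^\perp_{\nu_\alpha}+Q_{y_\alpha,\nu_\alpha})\,d\alpha\ge0$. By \eqref{stress} and \eqref{degenerate}, $\int q\,d\mu\le Ch^\beta$. We have $e-\tr\Ss=\Ts(\nu,\nu)-\Ss_\nu^\perp$ for every unit $\nu$. Applying \eqref{stress} to $\psi\psi_\alpha$ therefore shows that \eqref{trace} holds with $\kappa=1$, once we add $h^{-\beta}q\mu$ to $\phi_h$. So every weak limit of $(e-\tr\Ss)\mu$ is nonnegative. By \eqref{degenerate} its total mass is at most zero. This is the first claim of a).

Let $\mathcal R_h$ be the set of points $x$ such that $\int_Bq\,d\mu\le h^{(d-1)/2+\beta/2}$ for the ball $B=B_{\sqrt h\log(1/h)}(x)$. By Fubini's theorem its complement has volume at most $Ch^{1/2+\beta/2}\log^d(1/h)$. Hence
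\begin{equation}\label{irreg}
\int_{M\setminus\mathcal R_h}b\,d\mu\to0 .
\end{equation}
We claim that the blow-ups at any points $x_h\in\mathcal R_h$ subconverge in $L^1_{loc}$ to a flat partition.

The functions $\psi_\alpha$ vary on the scale $\ell$, so $\int\inf_B\psi_\alpha\,d\alpha\ge\frac12$. Thus $h^{-(d-1)/2}\int_BQ_{y_\alpha,\nu_\alpha}\,d\mu\to0$ for suitable $\alpha=\alpha_h$. Rotate $\nu_\alpha$ to the last basis vector and let $\bar\chi$ be a weak-$*$ limit of the blow-ups. The triangle defect of three points $z,z',z''$ is at least
\[
\sum_i\chi_i(z')(1-\chi_i(z))(1-\chi_i(z'')),
\]
and integrals of this expression pass to the weak limit. The law of $(A,B)$ has a positive density on $\{A_d,B_d>0\}$. So the expression vanishes for $\bar\chi$ at a.e.\ triple with $z_d<z'_d<z''_d$. Since $\sum_i\bar\chi_i=1$, it follows that for a.e.\ level $s$, the function $\bar\chi$ equals a single basis vector on $\{z_d<s\}$ or on $\{z_d>s\}$. Considering the supremum of the levels of the first kind shows that $\bar\chi$ is a flat partition. As the limit takes values in extreme points of the simplex, the convergence is strong.

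Flat profiles satisfy $\sqrt h|\nabla u_i|=I(u_i)$. So $\sqrt h|\nabla u_i|-I(u_i)\to0$ uniformly on $\mathcal R_h$. Everywhere, $|\sqrt h|\nabla u_i|-I(u_i)|^{3/2}\le C\sqrt h\,b\le C$. With \eqref{irreg}, this proves the second claim of a).

\emph{Step 4: Rectifiability.} Apply Step 1 with $\kappa=1$ and a fixed $A$. The upper Kuratowski limit of the sets $\mathcal G_A$ carries all but $CA^{-1/2}$ of $\omega$. At each of its points, $\int\gamma(|y-x|/r)\,d\omega\ge cA^{-d}r^{d-1}$ for all $r\le1/A$. Letting $A\to\infty$, we see that $\omega$ has positive upper $(d-1)$-density almost everywhere.

By a), every unoriented limit of $\sum_i\vv_i[\chi_h]$ has weight $\omega$, and its first variation is the limit of $\int\Ts:\nabla\xi\,d\mu$. By (A2) this first variation is bounded, in $M$ and hence in $\R^N$. By Allard's theorem the limit equals $\omega\otimes\delta_{T_x\Sigma}$, with $\omega=\vartheta\,\HH^{d-1}\llcorner\Sigma$ rectifiable.

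\emph{Step 5: Projection to a tangent plane.} We may assume $\phi_h\rightharpoonup\phi$. Fix $x_0\in\Sigma$ at which the rescaled varifolds converge to $\vartheta(x_0)$ times the tangent plane, and at which $\phi$ has finite upper $(d-1)$-density. This holds $\omega$-a.e. Take normal coordinates $(\bar x,x_d)$ at $x_0$ with $T_{x_0}\Sigma=\{x_d=0\}$. Dilate them by $1/r$ and multiply all measures by $r^{1-d}$. Choose $r=r_h\to0$ so slowly that $\eps:=\sqrt h/r\to0$ and that, on bounded sets:
\begin{itemize}
\item $\omega_h\rightharpoonup\vartheta(x_0)\HH^{d-1}\llcorner\{x_d=0\}$, and $\phi_h$ stays bounded;
\item the measures $\bar\Ss\mu$ and $\mathbf 1_{M\setminus\mathcal R_h}b\mu$ tend to zero, where $\bar\Ss=\sum_{j<d}\Ss^{jj}$.
\end{itemize}
Let $\zeta_1(\bar x)$ and $\zeta_2(x_d)$ be cutoffs supported in the unit balls and equal to $1$ near $0$. Now let $\varphi$ be a mollifier on $\R^{d-1}$, and for $1\le L\le1/\eps$ put
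\[
f_{h,L}(y)=\int\varphi_{L\eps}(\bar x-y)\,\zeta_1\zeta_2\,d\omega_h .
\]
In the dilated coordinates, (A2) reads $|\int\Ts:D\xi\,d\mu|\le C\int(r|\xi|+r|D\xi|+\eps|D^2\xi|)\,d\phi_h$. Insert the horizontal field $\xi=\zeta_1\zeta_2\,(\varphi_{L\eps}*\eta)(\bar x)$. The horizontal block of $\Ss$ is bounded by $\bar\Ss$, so
\[
\Big|\int f_{h,L}\dv\eta\,dy\Big|\le C\|\eta\|_\infty+\big(o(1)+C/L\big)\|D\eta\|_\infty .
\]
By Lemma~\ref{lem:const}, $f_{h,L_h}\to\vartheta(x_0)\zeta_1$ locally in measure whenever $L_h\to\infty$ and $L_h\eps\to0$.

\emph{Step 6: Counting the sheets.} We claim that for fixed $L$, the distance of $f_{h,L}$ from $2c_0\rho(x_0)\mathbb Z$ tends to zero in measure near $y=0$. Together with Step 5 and a diagonal choice of $L_h$, this proves b).

Use the coordinates $z=(x-(y,0))/\eps$ and the tube $\{|\bar z|\le2L,\ |x_d|\le2\}$. In these coordinates
\[
f_{h,L}(y)=(\rho(x_0)+o(1))\int\varphi_L(\bar z)\,\zeta_2\,(1-|u|^2)\,dz .
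\]
Put $\hat b=\sqrt h\,b$. By Fubini's theorem, the integral of $\hat b$ over the tube is bounded in $L^1(dy)$. Likewise, the integral over the tube of
\begin{equation}\label{tube}
\hat b\,\mathbf 1_{M\setminus\mathcal R_h}+\sqrt h\,\bar\Ss+(1-|u|^2)(1-\zeta_2)
\end{equation}
tends to zero in $L^1(dy)$. By Chebyshev's inequality, it suffices to treat sequences $y_h$ along which the first integral is at most some $K'$ and the second tends to zero.

Fix $\tau>0$. The function $\log\hat b$ is Lipschitz in $z$, and $1-|u|^2+|\nabla_zu|\le C\hat b^2$ by Lemma~\ref{lem:basic}. So the heights $z_d$ with $\hat b(0,z_d)<\tau$ contribute at most $C_LK'\tau$ to $f_{h,L}(y_h)$. The remaining heights with $|x_d|\le1$ are covered by boundedly many unit intervals. Along a subsequence, these form finitely many clusters of bounded diameter whose mutual distances diverge.

By \eqref{tube}, each cluster lies at bounded distance from a point of $\mathcal R_h$. By Step 3, the partitions converge around it to a flat partition. Suppose this limit has an interface. Then, by \eqref{tube} again, the interface is horizontal and $\zeta_2\to1$ there. Each cluster thus contributes $0$ or $2c_0\rho(x_0)$ in the limit. Letting $\tau\downarrow0$ proves the claim.

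\emph{Step 7: Proof of c).} The limit $\chi$ has finite perimeter by Lemma~\ref{lem:basic}. So $\HH^{d-1}$-a.e.\ point $x_0\notin\bigcup_i\partial^*\Omega_i$ is a density point of one phase. We can then choose $r_h$ so that, in addition, $u$ converges in $L^1_{loc}$ to a constant in the dilated coordinates. An integration by parts shows that $\int\varphi_L(\bar z)\zeta_2\,\partial_{z_d}u\,dz\to0$ in $L^1_{loc}(dy)$. Along the sequences of Step 6, this integral converges to the sum of the jumps across the limit interfaces, up to $C_LK'\tau$. A single jump is not zero. Hence the claim of Step 6 holds with $\mathbb Z\setminus\{1\}$ in place of $\mathbb Z$, and $\theta(x_0)\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Two thin layers will collapse at the same time in the limit flow. In the scheme one of them disappears slightly earlier, and this stops the motion before the other one is gone.

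\emph{Step 1: The data.} All functions depend only on the first coordinate $x$. Choose six short disjoint arcs of the circle, in cyclic order, and let $\log\rho$ be affine on each:
\[
\begin{array}{l|cccccc}
\text{arc}&\mathrm A&&&\mathrm B&&\\\hline
\text{phases from left to right}&1|4|3&3|2&2|1&1|2|3&3|4&4|1\\
\rho\text{ at the midpoint}&\eps&3&1&1&1&1\\
(\log\rho)'&2&-1&-1&1&-1+s&-1-s
\end{array}
\]
We first fix $\eps>0$ small and then $s>0$ much smaller. Normalizing $\rho$ does not affect the scheme. Consider the following ODE for the eight interfaces. An interface with phase $l$ on its left and phase $r$ on its right moves with velocity $-(\log\rho)'+\lambda_l-\lambda_r$. Here $\lambda\in\R^4$ is determined, up to a common constant, by the conservation of the four volumes. For $\lambda=(1,0,-1,-s)$, the six interfaces outside A are at rest, and so is a single interface $1|3$ in A.

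Let $d_A,d_B$ be the widths of the layers in A and B. Let $x^*$ be the state in which all interfaces sit at the midpoints, so that $d_A=d_B=0$. Solving the linear system for $\lambda$ at $x^*$ gives
\[
\dot d_A=-\frac{2s}{1+\eps},\qquad\dot d_B=-\frac{2\eps}{11+3\eps}+O(s).
\]
Run the ODE backward from $x^*$ for a short time $t_0$, and let $\chi^0$ be the resulting partition. The widths $d_A^{\rm ode},d_B^{\rm ode}$ of this solution decrease to zero at $t_0$ with nonzero speed. They satisfy $d_B^{\rm ode}\ge Nd_A^{\rm ode}$, where $N=c\eps/s$ is as large as we wish.

\emph{Step 2: One step of the scheme.} Put $\varrho=\sqrt{h\log(1/h)}$, and suppose $d_B\ge4\varrho$. On an arc of slope $a$ we have $\Ph_h\mathbf 1_{\{x>x_0\}}=\Phi((x+ah-x_0)/\sqrt{2h})$, up to exponentially small errors in $C^1$. Threshold $v=\Ph_h\chi^{n-1}$ with a multiplier $m$ such that $|m|\le r_0$, where $r_0$ is a small absolute constant, and put $\lambda=-\sqrt{\pi/h}\,m$. An interface at distance at least $4\varrho$ from all others moves by
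\begin{equation}\label{move}
h(-a+\lambda_l-\lambda_r)+O(h^2+\sqrt h|m|^3).
\end{equation}

In A, at a point where phases $1$ and $4$ tie for the maximum, we have $2v_1+v_3=1+m_1-m_4$ and $\frac13-Cr_0\le v_1\le\frac12+Cr_0$. At such a point $2v_1+v_3$ is strictly decreasing. The symmetric statement holds for phases $4$ and $3$, and $v_1-v_3$ is decreasing. So the new pattern in A is $1|4|3$ or $1|3$, and the interfaces move by $O(\sqrt h)$. In the first case, the two interfaces move by \eqref{move} plus inward displacements $\alpha_1,\alpha_2\ge0$, with $\alpha_1\ge c\sqrt h\,v_3$. If $d_A\le\varrho$, then $v_3\ge h^{1/4+o(1)}$ at the left interface, and so $\alpha_1\ge h^{5/6}$.

We next bound the actual multiplier $m=m^n$. Let $\chi^{[t]}$ be the result of thresholding with $tm$. Then $m\cdot\chi^{[t]}$ is pointwise nonincreasing in $t$. The four single interfaces connect all phases. Evaluating at $t=\min\{1,r_0/|m|\}$ therefore gives
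\[
m\cdot\int(\chi^n-\chi^{[0]})\,d\mu\le-c\sqrt h\,|m|\min\{|m|,r_0\}.
\]
By volume conservation, the integral equals $\int(\chi^{n-1}-\chi^{[0]})\,d\mu=O(h+\eps\sqrt h)$. So $|m|<r_0$ if $\eps$ is small. If $d_A\ge4\varrho$, or if the layer in A has vanished, the same argument gives $|m|\le C\sqrt h$.

\emph{Step 3: The evolution.} While $d_A\ge4\varrho$, \eqref{move} and the volume constraint show that the scheme is an Euler method for the ODE with local error $O(h^2)$. So it stays within $O(h)$ of the ODE solution.

Consider now the steps after $d_A$ first drops below $4\varrho$. We follow them as long as the layer in A exists, $d_B\ge4\varrho$, $d_A^{\rm ode}\ge\varrho/4$, and all positions are within $h^{1/3}$ of $x^*$. Let $\alpha$ be the accumulated sum of $\alpha_1+\alpha_2$. Since $\sum_n|m^n|^2\le C$ by Lemma~\ref{lem:EL}, the errors in \eqref{move} add up to $O(\sqrt h)$. Linearizing the volume constraints at $x^*$ costs $O(h^{2/3})$. The ODE solution satisfies the same linear relations with $\alpha=0$. As the weight in A is of order $\eps$, the accumulated multipliers $\sum h\lambda$ of the two evolutions differ by $O(\eps\alpha)+O(\sqrt h)$, up to a common constant. Hence
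\[
d_A=d_A^{\rm ode}-(1+O(\eps))\alpha+O(\sqrt h),
\]
and all positions differ from the ODE by at most $C\alpha+O(\sqrt h)$, with $C$ independent of $s$.

Since $d_A\ge0$, we get $\alpha\le5\varrho$. So the positions stay within $O(\varrho)$ of $x^*$, and $d_B\ge(N/4-C)\varrho\ge6\varrho$. Once $d_A^{\rm ode}\le\varrho/2$ we have $d_A\le\varrho$, and $\alpha$ grows by at least $h^{5/6}$ per step. This can last only for a time $O(\varrho h^{1/6})=o(\varrho)$. Therefore the layer in A vanishes while $d_A^{\rm ode}>\varrho/4$, and at that moment $5\varrho\le d_B\le O(\varrho)$.

From then on, the ODE for the seven remaining interfaces is stationary at every position. By \eqref{move} they move by $O(h^2)$ per step. On bounded time intervals, the layer in B thus survives, with $\sqrt h\ll d_B\to0$.

\emph{Step 4: Conclusion.} For $t>t_0$, the limit $\chi(t)$ is the state $x^*$, which has one interface $1|3$ in each of A and B. The scheme has two separated interfaces in B. So $\lim E_h(\chi_h(t))$ exceeds $E(\chi(t))$ by a positive constant for $t>t_0$, while the two agree for $t<t_0$. Thus \eqref{EC} fails for $T>t_0$.

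Suppose $\chi$ were a solution in the sense of \cite[Definition 1]{K}. The interfaces are flat, so the curvature identity forces $H_1=H_3$ on both interfaces $1|3$. On such an interface with slope $a$, the two curvature terms in De Giorgi's inequality add up to at least $\frac12\rho\,(\Lambda_1-\Lambda_3\pm2a)^2$, the sign being fixed by the orientation convention. Since $a=2$ in A and $a=1$ in B, the dissipation rate is bounded below by a positive constant for all $t>t_0$. For large $T$ the total dissipation exceeds the initial energy, a contradiction.
\end{proof}

\end{document}
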